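# Cusps of negatively curved Kähler manifolds are complex hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Siu and Yau proved that a complete Kähler manifold of finite volume and pinched negative curvature can be compactified by adding finitely many points. We determine the singularities at these points: they are finite quotients of cones over abelian varieties. Consequently every cusp is biholomorphic and bi-Lipschitz to a complex hyperbolic cusp, the manifold has a toroidal compactification, and the Siu–Yau compactification is projective with ample canonical divisor. The proof classifies all normal isolated singularities whose link is aspherical with virtually nilpotent fundamental group.

## 1. Introduction

Let $M$ be a complete noncompact Kähler manifold of dimension $n\ge2$, with finite volume and sectional curvature between two negative constants. Siu and Yau [SY] proved in 1982 that $M$ is the complement of finitely many points in a compact normal complex space $M^*$. Their theorem leaves open what these points are, and whether $M^*$ is projective.

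Riemannian geometry shows that the cusp groups are virtually nilpotent. Without the Kähler condition their nilpotency class can be arbitrarily large [On].

Let $A$ be an abelian variety and $N$ a line bundle on $A$ with $N^{-1}$ ample. Write $C(A,N)$ for the normal cone obtained by contracting the zero section of $N$. An **abelian cone quotient** is the germ at the vertex of $C(A,N)/G$, where $G$ is a finite group of automorphisms of the pair $(A,N)$ acting freely outside the zero section.

Let $H$ be the real Heisenberg group of dimension $2n-1$. The holomorphic isometries of complex hyperbolic $n$-space that preserve a given horoball form the group $H\rtimes U(n-1)$. A **complex hyperbolic cusp** is the quotient of the horoball by a torsion-free lattice in this group.

**Theorem A.** *Let $M$ be as above.*

1. *Every end of $M$ has a neighbourhood biholomorphic to a complex hyperbolic cusp. Under this biholomorphism the two metrics are uniformly equivalent.*
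2. *At each point of $M^*\setminus M$, the germ of $M^*$ is an abelian cone quotient. Hence $M$ has a projective orbifold compactification with disjoint boundary divisors of the form $A/G$. If the cusp groups are nilpotent, the compactification can be taken smooth, with boundary a disjoint union of abelian varieties with negative normal bundles.*
3. *The space $M^*$ is projective and log canonical, and $K_{M^*}$ is ample. In particular $M^*=\operatorname{Proj}\bigoplus_{k\ge0}H^0(M,K_M^k)$.*

We deduce this from a local statement in which no metric appears.

**Theorem B.** *A normal isolated singularity of dimension $n\ge2$ is an abelian cone quotient if and only if its link is aspherical and has virtually nilpotent fundamental group.*

Kollár asks which spaces are links of singularities [Ko, Problem 1]. Theorem B gives the answer for infranilmanifolds and isolated singularities.

**Corollary C.** *An infranilmanifold of dimension $2n-1\ge3$ is homotopy equivalent to the link of an isolated singularity if and only if it is diffeomorphic to $\Pi\backslash H$ for a torsion-free lattice $\Pi\subset H\rtimes U(n-1)$. A link that is homotopy equivalent to an infranilmanifold is diffeomorphic to it.*

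Asphericity cannot be dropped from Theorem B, since every finitely presented group is the fundamental group of a link [KK]. The cusps of Hilbert modular varieties show that "nilpotent" cannot be replaced by "solvable". They also show that nonpositive curvature does not suffice in Theorem A.

### Previous results

- Theorem A was known for ball quotients. See [AMRT] for arithmetic lattices, and Hummel–Schroeder [HS] and Mok [Mok] in general. Projectivity of $M^*$ for non-arithmetic lattices is Mok's theorem. These proofs start from the known parabolic subgroups of $PU(n,1)$.
- In variable curvature, $M$ was known to be quasi-projective [SY] and of log general type (see [Gu] for a more general theorem). Di Cerbo and Di Cerbo [DD] proposed extending their effective results on toroidal compactifications to this setting.
- For $n=2$, Theorem B belongs to the classical theory of surface singularities; see Wagreich [Wa] and Neumann [Ne]. That theory uses resolution graphs and 3-manifold topology.
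- Links of weighted homogeneous singularities are Sasakian. Sasakian nilmanifolds are Heisenberg quotients [CDMY1, CDMY2]. Aspherical Sasakian manifolds with nilpotent or solvable fundamental group were classified up to diffeomorphism by De Nicola–Yudin [DY] and Baues–Kamishima [BK].
- Rogov [Ro] recently proved that a virtually nilpotent fundamental group of an aspherical normal algebraic variety is virtually two-step nilpotent; see also [Sh]. That theorem concerns algebraic varieties and does not apply to punctured germs.

To my knowledge, Theorems A and B and Corollary C are new for every $n\ge3$. This includes the assertion that the cusp groups are virtually Heisenberg.

### Method

The starting point is the idea of Cappelletti-Montano, De Nicola, Marrero and Yudin [CDMY2]. They call a differential graded algebra *almost formal of index $l$* if it has a model $(R\otimes\bigwedge\langle y\rangle,\ dy=e)$, where $R$ has zero differential and $e^l\ne0=e^{l+1}$. They obtain such a model from transverse Hodge theory and compare it with the minimal model of a nilmanifold. The product of all the generators is the top class, and this forces all generators but one to be closed.

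A general link has no transversely Kähler flow. In §3 we apply the top-class argument to Hodge weights instead, and recover almost formality of maximal index. In §§4–6 we realize the almost formal model holomorphically: $R$ becomes the cohomology of $A$, and $y$ becomes the angular form of $N$. Section 7 contains the application to cusps.

## 2. Notation and quoted results

Let $(X,x)$ be a normal isolated singularity of dimension $n=m+1\ge2$, with link $L$. Fix a functorial resolution $\pi:Y\to X$, so that finite group actions lift to $Y$. Its reduced exceptional divisor $E=\sum E_i$ is connected and projective, with simple normal crossings. There is a divisor $B=\sum b_iE_i$ with all $b_i>0$ such that $-B$ is $\pi$-ample.

We use small representatives and shrink them when needed. Thus $Y$ retracts onto $E$, and $Y^\circ=Y\setminus E\cong L\times(0,1)$. The germ is algebraic by Artin's theorem, so the following results apply.

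**(F1) Weights of a link** [PS, Chapter 6; DH]. Each $H^k(L)$ carries a mixed Hodge structure with Hodge types $(p,q)$ satisfying $p,q\ge0$. For $k\ge n$ its weights are at least $k+1$. The group $H^{2n-1}(L)$ has type $(n,n)$. The map $H^1(E,\mathbb Q)\to H^1(L,\mathbb Q)$ is an isomorphism of mixed Hodge structures.

**(F2) The minimal model.** The Sullivan minimal model of $L$ carries a mixed Hodge structure, compatible with the product and the differential, that induces the structure in (F1). Indeed, $L$ has a multiplicative mixed Hodge diagram ([DH, Na]; see also [CC]). Every cohomologically connected such diagram has a minimal model in mixed Hodge structures ([CG, Theorem 3.17], extending [Mor]).

We use two further standard results.

**(F3) Negativity** [KM, Lemma 3.39]. If $D\neq0$ is supported on $E$ and $-D$ is $\pi$-nef, then every $E_i$ has positive coefficient in $D$.

**(F4) Mukai's theorem** [Mu]. Let $F$ be a bounded coherent complex on an abelian variety $A$. If $\mathbb H^*(A,F\otimes P)=0$ for every $P\in\operatorname{Pic}^0(A)$, then $F=0$. Indeed, all derived fibres of its Fourier–Mukai transform vanish, and the transform is an equivalence.

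**In §§3–5 we assume that $L$ is aspherical and that $\Gamma=\pi_1(L)$ is nilpotent.** Then $\Gamma$ is torsion-free, so it is a lattice in a simply connected nilpotent Lie group of dimension $2n-1$. Let $\mathfrak g$ be the Lie algebra of that group. The minimal model of $L$ is the Chevalley–Eilenberg algebra $\bigwedge\mathfrak g^*$ [Has].

## 3. The link is almost formal

**Proposition 3.1.** *The link $L$ is almost formal of index $m$, the Lie algebra $\mathfrak g$ is Heisenberg, and $H^1(L)$ is pure of weight one.*

*Proof.* Put $V=\mathfrak g_{\mathbb C}^*$. By (F2) and Deligne's splitting, $V=\bigoplus V^{p,q}$ with $\dim V^{p,q}=\dim V^{q,p}$, and the differential of $\bigwedge V$ preserves bidegrees.

Only $p,q\ge0$ occur. This holds on $V_{(1)}=\ker d=H^1(L,\mathbb C)$. It follows by induction on $V_{(j+1)}=d^{-1}(\bigwedge^2V_{(j)})$, and these spaces exhaust $V$ by nilpotency.

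Define the *excess* of an element of degree $k$ and bidegree $(p,q)$ to be $p+q-k$. Excess is additive under products. By (F1):

$$\text{a nonzero homogeneous cohomology class of degree}\ \ge n\ \text{has excess}\ \ge1.\tag{1}$$

The top class $\det V$ has excess exactly $1$.

Write $V=V_+\oplus V_-\oplus V_0\oplus U$, where

$$V_+=\bigoplus_{p>q}V^{p,q},\qquad V_-=\bigoplus_{p<q}V^{p,q},\qquad V_0=V^{0,0},\qquad U=\bigoplus_{p\ge1}V^{p,p}.$$

Let $r=\dim V_\pm$, $a=\dim V_0$ and $u=\dim U$. The lines $\det V_+$ and $\det V_-$ have the same excess $s\ge0$. The line $\det U$ has excess $u+2c$ for an integer $c\ge0$. The degree and the excess of the top class give

$$2r+a+u=2n-1,\qquad 2s+u+2c-a=1.$$

Therefore

$$r+a=n-1+s+c,\qquad 2s\le a+1.\tag{2}$$

We now construct two cohomology classes. Let $(P,Q)$ be the bidegree of $\det V_+$. A monomial with $p-q=P-Q$ contains every generator of $V_+$ and no generator of $V_-$. So the summands of the complex $\bigwedge V$ of bidegrees $(P,Q)$ and $(P+1,Q+1)$ are $\bigwedge V_0\otimes W_1$ and $\bigwedge V_0\otimes W_2$, where

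$$W_1=\det V_+,\qquad W_2=\det V_+\otimes V^{1,1}.$$

Up to shifts by $r$ and $r+1$, these are the Chevalley–Eilenberg complexes of the subalgebra $\mathfrak g_0=V_0^*$ with coefficients in $W_1$ and $W_2$. The actions come from the coadjoint action, so they are nilpotent. For a nonzero nilpotent module $W$, Engel's theorem gives $H^a(\mathfrak g_0,W)\cong W/\mathfrak g_0W\ne0$. We obtain:

- (i) a nonzero class of degree $r+a$ and excess $s-a$;
- (ii) if $V^{1,1}\ne0$, a nonzero class of degree $r+a+1$ and excess $s-a+1$.

Suppose $s+c\ge1$. Then class (i) has degree at least $n$, so $s\ge a+1$ by (1). This contradicts (2). Hence $s=c=0$.

It follows that $U=V^{1,1}$ has dimension $a+1>0$. Class (ii) therefore exists, and has degree $n$ and excess $1-a$. By (1), $a=0$. We have shown that

$$V=V^{1,0}\oplus V^{0,1}\oplus\mathbb Cy,\qquad \dim V^{1,0}=m,$$

with $y$ of type $(1,1)$.

For reasons of bidegree, $d$ vanishes on $V^{1,0}\oplus V^{0,1}$. In suitable bases $\xi_j$ of $V^{1,0}$ and $\eta_j$ of $V^{0,1}$ we have $dy=\sum_{j\le l}\xi_j\eta_j$. So the model is almost formal of index $l$.

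Every exact form is a multiple of $dy$. Thus the closed monomial $\xi_1\cdots\xi_m\eta_{l+1}\cdots\eta_m$ is not exact. It has excess $0$ and degree $2m-l$, so (1) gives $2m-l\le m$. Hence $l=m$, and all three assertions follow. ∎

## 4. The abelian variety and the line bundle

By Proposition 3.1 there is a central extension

$$1\to\langle z\rangle\to\Gamma\to\Lambda\to1,\qquad \langle z\rangle\cong\mathbb Z,\quad\Lambda\cong\mathbb Z^{2m},$$

whose class $e\in\bigwedge^2\Lambda^*$ is nondegenerate. The map $\Gamma\to\pi_1(Y)=\pi_1(E)$ is surjective, so (F1) gives $H_1(E,\mathbb Z)/\text{torsion}=\Lambda$.

Since $H^1(E)$ is pure of weight one, it injects into $\bigoplus H^1(E_i)$. A class in $H^{1,0}(E)$ gives holomorphic one-forms on the $E_i$ that agree on the intersections. Such a family has local holomorphic primitives on $E$. By the injectivity just noted, its periods are those of the original class. Integration therefore defines a holomorphic map

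$$\alpha:E\to A:=H^{1,0}(E)^*/\Lambda$$

to a complex torus of dimension $m$, inducing the identity on $\Lambda$.

**Proposition 4.1.** *After possibly replacing $z$ by $z^{-1}$, the following hold.*

1. *The meridian of $E_i$ equals $z^{a_i}$ in $\Gamma$, with $a_i\ge1$.*
2. *Exactly one component $E_0$ dominates $A$. It maps birationally to $A$, and $a_0=1$. Moreover $\pi_1(E)=\Lambda$.*
3. *Put $D=\sum a_iE_i$. Then $\mathcal O_Y(D)|_E\cong\alpha^*N$ for a line bundle $N$ with $N^{-1}$ ample and $c_1(N)=\pm e$.*

*Proof.* The class $e$ spans the kernel of $\bigwedge^2H^1(L)\to H^2(L)$. This map is a morphism of mixed Hodge structures, so $e$ has type $(1,1)$. We may therefore choose a holomorphic line bundle $N$ on $A$ such that the complement $N^\times$ of the zero section realizes the extension $\Gamma$, with $z$ the positively oriented fibre.

*The degree.* Extend $\alpha$ continuously to $Y$. Both $Y^\circ$ and $N^\times$ are aspherical, so there is a homotopy equivalence $f:Y^\circ\to N^\times$ inducing the identity on $\Gamma$. Its projection to $A$ is homotopic to $\alpha$. By homotopy lifting we may assume that it equals $\alpha$.

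Then $f$ is a nowhere vanishing continuous section of $\alpha^*N$ over $Y^\circ$. Its relative Chern class is an element

$$D=\sum a_iE_i\in H^2(Y,Y^\circ;\mathbb Z)=\bigoplus\mathbb Z[E_i].$$

Here $a_i$ is the winding number of $f$ around $E_i$. So the meridian of $E_i$ is $z^{a_i}$, and $c_1(\mathcal O(D))=\alpha^*c_1(N)$.

After rescaling, $f$ extends by zero across $E$ and maps $(\overline Y,\partial\overline Y)$ to the disc bundle of $N$ and its boundary. This map has degree $\pm1$, because it is a homotopy equivalence on boundaries. Pull back the product of the Thom class and the orientation class of $A$. This gives $\sum a_id_i=\pm1$, where $d_i\ge0$ is the degree of $\alpha|_{E_i}$. Replacing $(z,N)$ by $(z^{-1},N^{-1})$ if necessary, we have

$$\sum a_id_i=1.\tag{3}$$

*The sign of $N$.* We use the argument of Zariski's lemma. Let $\kappa$ be a translation-invariant Kähler form on $A$, and put $q_{ij}=E_i\cdot E_j\cdot\alpha^*\kappa^{m-1}$. Then $q_{ij}\ge0$ for $i\ne j$. Also $\sum_jq_{ij}b_j\le0$, since $-B$ is ample on $E_i$. With $x_i=a_i/b_i$ we get

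$$\sum_{i,j}q_{ij}a_ia_j=\sum_ix_i^2b_i\sum_jq_{ij}b_j-\sum_{i<j}q_{ij}b_ib_j(x_i-x_j)^2\le0.$$

By (3), the left side equals

$$\sum_ia_i\int_{E_i}\alpha^*\big(c_1(N)\,\kappa^{m-1}\big)=\int_Ac_1(N)\,\kappa^{m-1}.$$

So the Hermitian form of $N$ has nonpositive trace with respect to every $\kappa$, and is negative semidefinite. It is nondegenerate because $e$ is. Hence $N^{-1}$ is ample and $A$ is an abelian variety.

*The coefficients.* Now $-D$ is $\pi$-nef, and $D\ne0$ by (3). By (F3), all $a_i\ge1$. Equation (3) then shows that exactly one $d_i$ is nonzero, say $d_0$, and that $a_0=d_0=1$. The kernel of $\Gamma\to\pi_1(Y)$ is normally generated by the meridians, so it is $\langle z\rangle$. Thus $\pi_1(E)=\Lambda$.

*The line bundle.* Since $\pi_1(E)=\Lambda$, the group $H^2(E,\mathbb Z)$ is torsion-free and $\alpha^*$ is an isomorphism on integral $H^1$. It is then also an isomorphism on $H^1(\mathcal O)=\operatorname{Gr}_F^0H^1$. The exponential sequence gives the following property.

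> $(*)$ A line bundle on $E$ whose real Chern class is $\alpha^*c_1(T)$, with $T\in\operatorname{Pic}(A)$, is isomorphic to $\alpha^*(T\otimes P)$ for some $P\in\operatorname{Pic}^0(A)$.

Twisting $N$ by an element of $\operatorname{Pic}^0(A)$ now gives assertion 3. ∎

The proof of $(*)$ used only that $\alpha$ is an isomorphism on fundamental groups. So $(*)$ remains true after base change by an isogeny of $A$.

## 5. A vanishing theorem

We now use asphericity a second time, to prove that $R^1\pi_*\mathcal O_Y(-E)=0$.

Let $\mathbb U$ be a unitary local system of rank one on $Y^\circ$. Suppose its monodromy around $E_i$ is $\exp(-2\pi\sqrt{-1}\rho_i)$, with $\rho_i\in[0,1)$ rational. Let $\mathcal U$ be its Deligne extension to $Y$. This line bundle is locally generated by $\prod w_i^{\rho_i}\cdot v$, where $w_i$ is a local equation of $E_i$ and $v$ is a multivalued flat section. Its real Chern class is $-\sum\rho_i[E_i]$. Let $Z$ be the union of the $E_i$ with $\rho_i=0$.

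The next lemma is a form of the Hodge-theoretic surjectivity that underlies the vanishing theorems of Kollár and Esnault–Viehweg [EV]. We include a proof.

**Lemma 5.1.** *There is a natural surjection $H^k(L,\mathbb U)\to H^k(Z,\mathcal U|_Z)$. For trivial $\mathbb U$, its composite with $H^k(E,\mathbb C)\to H^k(L,\mathbb C)$ is the usual map. The same holds on every finite unramified cover of $Y$.*

*Proof.* Let $j:Y^\circ\to Y$ be the inclusion, and put $\mathbb S=j_*\mathbb U$. No residue $\rho_i$ is a positive integer, so $\Omega^\bullet_Y(\log E)\otimes\mathcal U$ computes $Rj_*\mathbb U$ [De]. The maps of complexes

$$\mathbb S\to\Omega_Y^\bullet(\log E)\otimes\mathcal U\to\mathcal U\to\mathcal U|_Z$$

give, in the limit over neighbourhoods of $E$,

$$H^k(E,\mathbb S)\to H^k(L,\mathbb U)\to H^k(Z,\mathcal U|_Z).$$

The stalks of $\mathbb S$ vanish along each $E_i$ with $\rho_i\neq0$, so the first group is $H^k(Z,\mathbb S)$. It suffices to show that the composite is surjective.

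Choose $\ell\geq1$ with all $\ell\rho_i$ integral. Let $E_I$ be an intersection of components of $Z$. Give it the orbifold structure obtained by taking $\ell$-th roots of those $w_i$ for which $\rho_i\ne0$. It is then a compact Kähler orbifold, on which $\mathbb U$ defines a flat unitary orbifold line bundle. The sheaves of flat and of holomorphic sections of this bundle are $\mathbb S|_{E_I}$ and $\mathcal U|_{E_I}$.

By the Mayer–Vietoris resolutions for the components of $Z$, our composite is induced by the projection of Čech double complexes of smooth orbifold forms

$$\bigoplus_I\mathcal A^\bullet(E_I,\mathbb U)\longrightarrow\bigoplus_I\mathcal A^{0,\bullet}(E_I,\mathbb U).$$

By Hodge theory on compact Kähler orbifolds, the harmonic $\mathbb U$-valued $(0,q)$-forms are the conjugates of the holomorphic $\overline{\mathbb U}$-valued $q$-forms. They are closed, and restriction to a smaller stratum preserves them. They therefore form a subcomplex of the left side that maps quasi-isomorphically to the right side. This proves surjectivity. ∎

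For real $t\ge0$, let $Z_t$ be the union of the $E_i$ with $ta_i\in\mathbb Z$. For small $\varepsilon>0$, put

$$Q_t=\mathcal O_Y(-\lceil tD\rceil)\big/\mathcal O_Y(-\lceil(t+\varepsilon)D\rceil)=\mathcal O_Y(-\lceil tD\rceil)|_{Z_t}.$$

This is a coherent sheaf on $E$. It is zero outside a discrete set of rational values of $t$. For an integer $k$ we have $Q_k=\alpha^*N^{-k}$.

**Proposition 5.2.** *We have $R\alpha_*\mathcal O_E=\mathcal O_A$, and $R\alpha_*Q_t=0$ for $t\notin\mathbb Z$.*

The use of (F4) below follows Hacon's approach to generic vanishing [Hac].

*Proof.* Every $P\in\operatorname{Pic}^0(A)$ comes from a unitary character $\chi$ of $\Lambda$. Suppose first that $\chi\ne1$. Then $H^*(A,\chi)=0$. Since $L$ is homotopy equivalent to a circle bundle over $A$, the Gysin sequence gives $H^*(L,\chi)=0$. By Lemma 5.1, $H^*(E,\alpha^*P)=0$. Also $H^*(A,P)=0$.

Now suppose $\chi=1$. Multiplication by $e$ is injective on $H^{k-1}(A,\mathbb C)$ for $k\le m$. So the Gysin sequence shows that $H^k(A,\mathbb C)\to H^k(L,\mathbb C)$ is surjective in that range. By Lemma 5.1, the map

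$$H^k(A,\mathcal O_A)\to H^k(E,\mathcal O_E)$$

is surjective for $k\le m$. It is injective because $E_0\to A$ is birational. For $k>m$ both sides vanish.

Thus the cone of $\mathcal O_A\to R\alpha_*\mathcal O_E$ has no cohomology after twisting by any $P$. It is zero by (F4).

Next let $t\notin\mathbb Z$ be rational, and choose $\ell\ge1$ with $\ell t\in\mathbb Z$. Pass to the unramified cover $Y'\to Y$ corresponding to $\ell\Lambda\subset\Lambda$, and denote pullbacks by primes. Then $\alpha':E'\to A$ is the base change of $\alpha$ by the multiplication map $[\ell]:A\to A$.

The cover $L'$ of $L$ is aspherical, and its group $\Gamma'$ is the preimage of $\ell\Lambda$ in $\Gamma$. The commutator pairing is bilinear, so $[\Gamma',\Gamma']\subset\langle z^{\ell^2}\rangle$. Hence $\Gamma'$ has a unitary character $\chi$ with

$$\chi(z)=\exp(2\pi\sqrt{-1}\,t)\ne1.$$

A central element acts trivially on group cohomology, while $z$ acts on the coefficients by a scalar different from $1$. Therefore

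$$H^*(L',\chi)=H^*(\Gamma',\chi)=0.$$

By Proposition 4.1(1), the residues of the Deligne extension $\mathcal U$ of $\chi$ are $\lceil ta_i\rceil-ta_i$. They vanish exactly on the components of $Z'_t$. The real Chern class of $\mathcal U(\lceil tD'\rceil)|_{E'}$ is

$$t[D']=\alpha'^*c_1\big(N^{t\ell^2}\big).$$

By $(*)$, this line bundle is $\alpha'^*T$ for some $T\in\operatorname{Pic}(A)$. So $\mathcal U|_{Z'_t}=Q'_t\otimes\alpha'^*T$.

Multiplying $\chi$ by the unitary characters of $\ell\Lambda$ leaves $\chi(z)$ unchanged, and twists $T$ by all elements of $\operatorname{Pic}^0(A)$. Lemma 5.1 therefore gives

$$\mathbb H^*(A,R\alpha'_*Q'_t\otimes T\otimes P)=0\quad\text{for all }P\in\operatorname{Pic}^0(A).$$

By (F4) and flat base change, $[\ell]^*R\alpha_*Q_t=R\alpha'_*Q'_t=0$. Hence $R\alpha_*Q_t=0$. ∎

**Corollary 5.3.** $R^1\pi_*\mathcal O_Y(-E)=0$.

*Proof.* Proposition 5.2 gives $H^1(E,Q_t)=0$ for $t\notin\mathbb Z$. For an integer $k\ge1$ it gives $H^1(E,Q_k)=H^1(A,N^{-k})$, which vanishes because $N^{-1}$ is ample.

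All $a_i$ are positive, so $\lceil tD\rceil=E$ for small $t>0$. The sheaf $\mathcal O(-E)/\mathcal O(-kD)$ therefore has a finite filtration with quotients $Q_t$, $0<t<k$, and its $H^1$ vanishes. The sheaves $\mathcal O(-kD)$ are cofinal with the sheaves $\mathfrak m_x^k\mathcal O(-E)$. The theorem on formal functions finishes the proof. ∎

## 6. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** The link of an abelian cone quotient is a free finite quotient of a principal circle bundle over a torus. It is therefore aspherical with virtually nilpotent fundamental group.

Conversely, let $(X_0,x_0)$ have an aspherical link with virtually nilpotent fundamental group $\Pi$. Choose a nilpotent normal subgroup $\Gamma$ of finite index, and put $G=\Pi/\Gamma$. If $\Pi$ is nilpotent, take $G=1$. By the Grauert–Remmert extension theorem, the corresponding cover of $X_0\setminus\{x_0\}$ extends to a normal germ $(X,x)$. We have $X_0=X/G$, and $G$ acts freely outside $x$. Sections 3–5 apply to $X$.

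*The group action.* The group $G$ acts on $Y$ and $E$. By the construction of $\alpha$, it acts on $A$ by affine automorphisms for which $\alpha$ is equivariant.

Each element of $G$ permutes the meridians and sends $z$ to $z^{\pm1}$. All $a_i$ are positive, so it fixes $z$ and preserves $D$. Hence $G$ acts on $\mathcal O(D)$ and fixes its canonical section $s_D$. Proposition 5.2 gives $N=\alpha_*(\mathcal O(D)|_E)$. So $G$ acts on $(A,N)$, and the isomorphism $\mathcal O(D)|_E\cong\alpha^*N$ is equivariant.

*Extension from $E$ to $Y$.* This step is a variant of Grauert's linearization argument [Gr]. Let $\iota:E\to Y$ be the inclusion, and put $\mathcal I=\iota^{-1}\mathcal O_Y(-E)$. Corollary 5.3 says that $H^1(E,\mathcal I)=0$. The exponential maps give exact sequences of sheaves of abelian groups on $E$:

$$0\to\mathcal I\otimes\operatorname{Lie}A\to\iota^{-1}\mathcal Hol(Y,A)\to\mathcal Hol(E,A)\to0,$$

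$$0\to\mathcal I\to\iota^{-1}\mathcal O_Y^*\to\mathcal O_E^*\to1.$$

By the first sequence, $\alpha$ extends to a holomorphic map $\tilde\alpha:Y\to A$ after shrinking $Y$. The germs of such extensions form an affine space over $H^0(E,\mathcal I)\otimes\operatorname{Lie}A$, on which $G$ acts affinely. Taking the barycentre of an orbit, we may assume that $\tilde\alpha$ is equivariant.

By the second sequence, the isomorphism $\mathcal O(D)|_E\cong\alpha^*N$ extends to an isomorphism $\mathcal O(D)\cong\tilde\alpha^*N$. The germs of such extensions form an affine space over $H^0(E,\mathcal I)$, so we may again choose an equivariant one.

The section $s_D$ of $\tilde\alpha^*N$ now defines an equivariant holomorphic map

$$\Phi:Y\to N$$

to the total space of $N$. The pullback of the zero section under $\Phi$ is $D$.

*The isomorphism.* Since $X$ is normal, $\Phi$ induces an equivariant map of germs $\varphi:X\to C(A,N)$. The preimage of the vertex is $\{x\}$. So, for suitable representatives, $\varphi$ is a finite branched covering and $\Phi$ is proper over a neighbourhood of the zero section.

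By Proposition 4.1(2), a general point of the zero section has exactly one preimage under $\Phi$, and that preimage lies on $E_0$ only. The map $\Phi$ is a local isomorphism there, because $E_0\to A$ is birational and $a_0=1$. By properness, nearby points also have exactly one preimage.

Thus $\varphi$ has degree one. Its target is normal, so it is an isomorphism. Dividing by $G$ gives $X_0\cong C(A,N)/G$. ∎

### The hyperbolic structure of a cone

We recall the classical description (compare [Mok]). Give $N$ a Hermitian metric with translation-invariant curvature. Such a metric is unique up to a constant factor, so it is $G$-invariant. Let $h$ be the squared norm function on $N$, and put $\delta=-\log h$.

In suitable linear coordinates $\zeta$, the pullback of $N$ to $\mathbb C^m$ has a holomorphic frame of squared norm $e^{|\zeta|^2}$. Write the fibre coordinate as $w=e^{\sqrt{-1}\tau}$. On the universal cover $\mathbb C^m\times\mathbb C$ of $N^\times$ we then have

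$$\delta=2\operatorname{Im}\tau-|\zeta|^2.$$

So $\{\delta>0\}$ is the Siegel model of complex hyperbolic space, and the sets $\{\delta>R\}$ with $R>0$ are horoballs.

The group $\Pi=\pi_1(N^\times/G)$ acts freely and properly discontinuously by biholomorphisms that preserve $\delta$. It acts cocompactly on the level sets of $\delta$. Hence $\Pi$ is a torsion-free lattice in $H\rtimes U(m)$. The punctured neighbourhoods $\{\delta>R\}$ of the vertex of $C(A,N)/G$ are therefore complex hyperbolic cusps, and the link is diffeomorphic to $\Pi\backslash H$. Conversely, every complex hyperbolic cusp arises in this way [HS, Mok].

Put

$$\sigma=d\zeta_1\wedge\dots\wedge d\zeta_m\wedge\frac{dw}{w},\qquad|\sigma|^2=(\sqrt{-1})^{n^2}\sigma\wedge\bar\sigma,\qquad\psi=-(n+1)\log\delta.$$

The complex hyperbolic metric satisfies

$$\omega_{\rm hyp}=\sqrt{-1}\,\partial\bar\partial\psi,\qquad\omega_{\rm hyp}^n=\text{const}\cdot e^\psi|\sigma|^2.\tag{4}$$

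The form $\sigma$ is well defined and nowhere zero on $N^\times$, and it has a simple pole along the zero section. The group $G$ multiplies it by a character. So $\sigma^{\otimes|G|}$ trivializes a multiple of the canonical divisor of $C(A,N)/G$. Since the pole is simple, $C(A,N)$ is log canonical, and so is its quotient [KM, Proposition 5.20].

**Proof of Corollary C.** Normalization does not change a connected link of an isolated singularity. By Theorem B and the description above, the links that are homotopy equivalent to infranilmanifolds are, up to diffeomorphism, exactly the manifolds $\Pi\backslash H$. Homotopy equivalent infranilmanifolds are diffeomorphic [LR]. ∎

## 7. Proof of Theorem A

Let $\omega$ be the Kähler form of $M$. Each end of $M$ has a neighbourhood diffeomorphic to $F\times(0,\infty)$, where $F$ is a compact quotient of a horosphere. The manifold $F$ is aspherical, and $\pi_1(F)$ is virtually nilpotent by the Margulis lemma [Eb, BGS].

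**The singularities.** The ends of $M$ correspond to the points $x\in M^*\setminus M$. The link of $x$ and the manifold $F$ are cross-sections of two product structures on the same end, so they are homotopy equivalent. By Theorem B, $(M^*,x)\cong C(A,N)/G$.

By §6, the end is biholomorphic to a complex hyperbolic cusp, $K_{M^*}$ is $\mathbb Q$-Cartier, and $M^*$ is log canonical.

**Ampleness.** The volume form $\omega^n$ defines a metric on $K_M$ with curvature $-\operatorname{Ric}(\omega)>0$. Near $x$, write $\omega^n=e^\phi|\sigma|^2$. Then $\phi$ is strictly plurisubharmonic on a punctured neighbourhood of $x$. The germ is normal of dimension at least two, so $\phi$ is bounded above near $x$ [GR].

Choose a local embedding $\beta:(M^*,x)\to(\mathbb C^k,0)$, and a cutoff function $\theta$ equal to $1$ near $x$. For small $\varepsilon>0$, the function

$$\phi_1=\phi+\varepsilon\theta\log\|\beta\|^2$$

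is still strictly plurisubharmonic outside $x$. The components of $\beta$, pulled back to $N$, vanish on the zero section, so $\|\beta\|^2=O(h)$. Hence $\phi_1\le-\varepsilon\delta+O(1)$ near $x$.

Let $f$ be either $\|\beta\|^2$ or $\psi$. In both cases $f$ is strictly plurisubharmonic, and $f-\phi_1\to+\infty$ at $x$. For a large constant $C_0$, take the regularized maximum of $\phi_1$ and $f-C_0$ on a small neighbourhood of $x$. It is strictly plurisubharmonic, equals $\phi_1$ near the boundary of that neighbourhood, and equals $f-C_0$ near $x$. Make this modification at every cusp.

With $f=\|\beta\|^2$, we obtain a smooth metric with strictly plurisubharmonic weights on a Cartier multiple of $K_{M^*}$. By Grauert's embedding theorem [Gr], $K_{M^*}$ is ample. Pluricanonical sections on $M$ extend to $M^*$ by normality. This proves part 3.

Now replace each germ $C(A,N)/G$ by $N/G$. The negative of the exceptional divisor is relatively ample, so the resulting compactification is projective. If the cusp groups are nilpotent we may take $G=1$. This proves part 2.

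**Equivalence of the metrics.** With $f=\psi$, the same construction gives a volume form $\Omega$ on $M$ for which $\omega_0=-\operatorname{Ric}(\Omega)$ is Kähler. By (4), far out in each cusp $\omega_0=\omega_{\rm hyp}$ and $\omega_0^n/\Omega$ is constant. So $\omega_0$ is complete with bounded curvature, and $\omega_0^n/\Omega$ lies between two positive constants.

Yau's Schwarz lemma [Ya] bounds the derivative of a holomorphic map from a complete Kähler manifold with Ricci curvature bounded below to one with bisectional curvature bounded above by a negative constant. The identity map $(M,\omega_0)\to(M,\omega)$ satisfies these hypotheses. Hence

$$\omega\le C_1\omega_0.\tag{5}$$

For the reverse inequality, put $v=\log(\Omega/\omega^n)$. Then $\sqrt{-1}\,\partial\bar\partial v=\omega_0+\operatorname{Ric}(\omega)$. Take the trace with respect to $\omega$ and apply the arithmetic–geometric mean inequality:

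$$\Delta_\omega v\ \ge\ n\,(\omega_0^n/\omega^n)^{1/n}-C_2\ \ge\ C_3\,e^{v/n}-C_2,\qquad C_3>0.$$

On a complete manifold with Ricci curvature bounded below, this inequality forces $v$ to be bounded above, by the Cheng–Yau maximum principle [CY]. Hence $\omega_0^n\le C_4\omega^n$.

The eigenvalues of $\omega_0$ with respect to $\omega$ are bounded below by (5), and their product is bounded above. So each of them is bounded above. The two metrics are uniformly equivalent, which proves part 1. ∎
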